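\documentclass[leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcR}{\mathcal{R}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\mcV}{\mathcal{V}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\medskip\noindent\emph{\underline{Step #1:} #2}\par\smallskip}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\title{Large Data Wave Operators and Arbitrary Damping Rates near Homogeneous Plasma Equilibria in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

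\begin{document}

\begin{abstract}
A collisionless plasma filling $\R^3$ is described by either the unscreened Vlasov-Poisson system or the relativistic Vlasov-Maxwell system. We solve the final state problem for both models near every radially nonincreasing Schwartz equilibrium, including the Maxwellian and Maxwell-J\"uttner distributions. Each Schwartz scattering state, of any size and total charge, is attained by a solution defined for large times, which is unique among sufficiently regular solutions whose fields decay like $t^{-4}$. The fields have a self-similar limiting profile. If the first nonvanishing multipole of the scattering state has order $m$, then the electric field decays exactly like $t^{-4-m}$, and every $m\geq0$ occurs.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

We study particles of unit charge and mass that move through a fixed, uniform background of opposite charge. Their distribution at time $t$, position $x\in\R^3$, and momentum $p\in\R^3$ is $F(t,x,p)$. To treat two models at once, let $\kappa\in\{0,1\}$ and put
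$$\gamma=\sqrt{1+\kappa|p|^2},\qquad v=p/\gamma.$$
Given a homogeneous equilibrium $\mu(p)$, the particles obey
\begin{equation}
\tag{V}\label{V}
\partial_tF+v\cdot\nabla_xF+(E+\kappa v\times B)\cdot\nabla_pF=0,\qquad
\rho=\int(F-\mu)\,dp,\qquad j=\int v(F-\mu)\,dp.
\end{equation}
For $\kappa=0$ we obtain the Vlasov-Poisson system by imposing
\begin{equation}
\tag{P}\label{P}
E=\nabla\Delta^{-1}\rho,\qquad B=0.
\end{equation}
For $\kappa=1$ we obtain the relativistic Vlasov-Maxwell system by imposing
\begin{equation}
\tag{M}\label{M}
\partial_tE=\curl B-j,\qquad\partial_tB=-\curl E,\qquad\dv E=\rho,\qquad\dv B=0.
\end{equation}
A solution is Landau damped if its fields tend to zero and $F(t,y+tv,p)$ converges to a limit $\mu(p)+h(y,p)$. The \emph{final state problem} asks whether a prescribed $h$ is attained by a solution. The map that sends $h$ to this solution is the \emph{wave operator}.

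For the Vlasov-Poisson system on the torus, this question has been studied since the work of Caglioti and Maffei \cite{CM}; see also \cite{HV}. Nonlinear damping for the Cauchy problem was proved in \cite{MV}, and wave operators near stable equilibria were constructed in Gevrey classes in \cite{BCGIR,IPWWG}. In the whole space, nonlinear damping is known for screened interactions \cite{BMM1,HNR1}. The Coulomb interaction is harder, because long waves oscillate at the plasma frequency and are damped very weakly or not at all \cite{BMM2,GSch,HNR2,LNX,Nguyen1}. The nonlinear results in the literature concern small perturbations of the heavy-tailed Poisson equilibrium \cite{IN,IPWW,NWZ}, or the related Vlasov-Klein-Gordon model \cite{Nguyen2}; see \cite{WXX} for a recent discussion of the Maxwellian. For the Vlasov-Maxwell system near a nonzero homogeneous equilibrium in $\R^3$, the damping results that we know of are linear \cite{HNR3,Smith}. To our knowledge, the final state problem has been open for both systems near any such equilibrium, even for small $h$.

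We solve it here without a smallness condition. Our starting point is an idea of Mattingly, Pankavich, and Ben-Artzi \cite{MPB1}, who studied plasmas of finite mass. They expand the charge density in powers of $t^{-1}$ in the frame of free transport, and they gain one power of decay each time the charges of different species cancel in a coefficient. We show that a homogeneous equilibrium supplies such a cancellation by itself, for every $h$, and that it is worth exactly two powers of $t$. This brings the fields down to $t^{-4}$, a rate at which the nonlinear problem can be closed. Cancellation within $h$ then produces every faster integer rate.

\medskip
\textbf{Organization of the paper.} The rest of Section \ref{sec:intro} reviews the relevant earlier work, states the theorems, and outlines the argument. Section \ref{sec:lemmas} contains the linear estimates. The theorems are proved in Section \ref{sec:proofs}, using one lemma on the translated distribution function whose proof is deferred to Section \ref{sec:g}.

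\subsection{Overview}
We write $X\lesssim Y$ if $X\leq CY$ with $C$ independent of time, and $X\sim Y$ if also $Y\lesssim X$. In the statements of the theorems, these relations refer to sufficiently large $t$.

\textbf{Assumption on the equilibrium.} Throughout,
\begin{equation}
\tag{A}\label{A}
\mu\not\equiv0\text{ is a radial Schwartz function that is nonincreasing in }|p|.
\end{equation}
This includes $e^{-|p|^2/2}$ and $e^{-\sqrt{1+|p|^2}}$. It also includes compactly supported equilibria, which can carry undamped linear waves \cite{Nguyen1}. By \eqref{A}, there is a radial Schwartz function $\nu\geq0$ with
$$\nabla_p\mu=-\nu v,\qquad\omega^2:=\int\nu v_1^2\,dp>0.$$
The number $\omega$ is the plasma frequency.

\subsection{Review of Previous Results}
\subsubsection{Wave Operators near Vacuum}
When $\mu=0$, the fields generically decay like $t^{-2}$, and the particle trajectories need a logarithmic correction. Modified wave operators were constructed for the Vlasov-Poisson system in \cite{Big2,FOPW,ST} and for the Vlasov-Maxwell system in \cite{Big1}.

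\subsubsection{Charge Cancellation}
Faster rates near vacuum are given by the following result, which we quote only for comparison.

\begin{theorem}[\cite{MPB1}]
For each $m\in\N_0$, the multispecies Vlasov-Poisson system in $\R^3$ has a neutral solution of finite mass with $\|E(t)\|_\infty\sim t^{-2-m}$ and $\|\rho(t)\|_\infty\sim t^{-3-m}$.
\end{theorem}

The same authors extended this to small solutions of the Vlasov-Maxwell system in \cite{MPB2}. In both papers, $m$ is the order of the first nonvanishing term in a multipole expansion of the scattering state. We now define that expansion in our setting.

\subsection{Notation}
Let $U=(E,B)$. Let $\Pi=\nabla\Delta^{-1}\dv$ if $\kappa=0$, and let $\Pi$ be the identity if $\kappa=1$. For a function $u$ on $\R^3$ and $t\geq1$, we use the self-similar Sobolev norm
$$|u|_{M,t}:=\|u(t\,\cdot)\|_{H^M}=t^{-3/2}\big\|\jb{tk}^M\hat u(k)\big\|_{L^2},$$
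where $\jb{k}=\sqrt{1+|k|^2}$. For a time-dependent function we abbreviate $|u(t)|_M:=|u(t)|_{M,t}$.

Given a real Schwartz function $h$ on $\R^6$, define $\tilde h(y,q)=\gamma^5h(y,p)$ at $q=v(p)$. When $\kappa=1$, extend $\tilde h$ by zero to $|q|\geq1$. Then $\tilde h$ is also a Schwartz function. Following \cite{MPB1,MPB2}, the multipoles of $h$ are
\begin{equation}
\label{multipoles}
\rho_\ell(q)=\sum_{|\beta|=\ell}\frac{1}{\beta!}\,\partial_q^\beta\int(-y)^\beta\tilde h(y,q)\,dy,\qquad
j_\ell(q)=\sum_{|\beta|=\ell}\frac{1}{\beta!}\,\partial_q^\beta\int(-y)^\beta q\,\tilde h(y,q)\,dy.
\end{equation}
We say that $h$ cancels to order $m\in\N_0$ if
\begin{equation}
\tag{C$_m$}\label{Cm}
\Pi j_\ell\equiv0\qquad\text{for all }0\leq\ell<m.
\end{equation}
This condition is empty for $m=0$. For $\kappa=0$ it is equivalent to $\rho_0\equiv\dots\equiv\rho_{m-1}\equiv0$ (Lemma \ref{Lfree}).

\subsection{Main Results}
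The following theorems hold for both $\kappa=0$ and $\kappa=1$, under assumption \eqref{A}.

\begin{theorem}
\label{T1}
Let $h$ be any real Schwartz function on $\R^6$. There is $M_0=M_0(\mu,h)$ with the following property. For every integer $M\geq M_0$, there exist $T\geq1$ and a classical solution $(F,U)$ on $[T,\infty)$ such that
\begin{equation}
\label{class}
\sup_{t\geq T}t^4|U(t)|_M<\infty,\qquad
\lim_{t\to\infty}\sup_{y,p}\big|F(t,y+tv,p)-\mu(p)-h(y,p)\big|=0.
\end{equation}
In particular, $\|E(t)\|_\infty+\|B(t)\|_\infty\lesssim t^{-4}$. On any half-line $[T,\infty)$ with $T\geq1$, at most one classical solution satisfies \eqref{class}. If $\mu+h\geq0$, then $F\geq0$. If $h$ is replaced by $\varepsilon h$ with $|\varepsilon|$ sufficiently small, then one may take $T=1$.
\end{theorem}

By uniqueness, the solutions obtained for different $M$ agree where both are defined. We may therefore speak of \emph{the} solution with scattering state $h$.

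\begin{theorem}
\label{T2}
For every $m\in\N_0$, there are $h\in C_c^\infty(\R^6)$ and a classical solution on $[1,\infty)$, with $F\geq0$ and scattering state $h$, such that
$$\|\nabla_x^iE(t)\|_\infty\sim t^{-4-m-i},\qquad\|\nabla_x^iB(t)\|_\infty\lesssim t^{-4-m-i}\qquad\text{for all }i\in\N_0.$$
If $\kappa=0$, then also $\|\rho(t)\|_\infty\sim t^{-5-m}$.
\end{theorem}

We will deduce Theorem \ref{T2} from a description of the asymptotics for general $h$.

\begin{theorem}
\label{T3}
Let $h$ satisfy \eqref{Cm}, and let $(F,U)$ be the solution with scattering state $h$. There is a profile $\mcU_m=(\mcE_m,\mathcal B_m)\in\bigcap_MH^M(\R^3)$, depending only on $\mu$, $m$, and $\Pi j_m$, such that for every $i\in\N_0$,
\begin{gather}
\sup_x\Big|t^{4+m+i}\nabla_x^iU(t,x)-(\nabla^i\mcU_m)\Big(\frac xt\Big)\Big|\lesssim t^{-1},\label{profile}\\
\sup_{y,p}\big|F(t,y+tv,p)-\mu(p)-h(y,p)\big|\lesssim t^{-2-m}.\label{scatrate}
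\end{gather}
The profile satisfies $\Pi\mcE_m=\mcE_m$ and
\begin{equation}
\label{balance}
\Pi\int_1^\infty\sigma^{-4-m}\int\nu v\,\Big[v\cdot\mcE_m\Big(\frac{q+(\sigma-1)v}{\sigma}\Big)\Big]\,dp\,d\sigma=\Pi j_m(q).
\end{equation}
Moreover, $\mcE_m\not\equiv0$ if and only if $\Pi j_m\not\equiv0$.
\end{theorem}

\begin{remark}
For $m=0$, we have $\Pi j_0\not\equiv0$ exactly when $\int h(y,\cdot)\,dy\not\equiv0$. Thus the rate $t^{-4}$ is sharp for generic $h$. It is also the rate of the non-oscillatory part of the linearized electrostatic field in \cite{BMM2}. In contrast with the vacuum case, scattering is linear for every $h$, whether or not it is neutral.
\end{remark}

\begin{remark}
Equation \eqref{balance} says that the current induced in the background cancels the free current of $h$ at leading order. The profile is therefore not the vacuum field of a multipole, as it is in \cite{MPB1,MPB2}. Physically, the solutions are superpositions of dressed particles in the sense of Rostoker \cite{Ros}.
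\end{remark}

\begin{remark}
We do not prove asymptotic stability for the Cauchy problem. Generic localized initial data excite plasma waves, which decay far more slowly than $t^{-4}$ already at the linear level \cite{BMM2,HNR3}. The bound in \eqref{class} selects, for each $h$, the solution that carries no such waves at infinity. For large $h$, we construct this solution only for $t\geq T$.
\end{remark}

\subsection{Strategy of the Proof}
Set $g(t,y,p)=F(t,y+tv,p)-\mu(p)$ and $D=\nabla_pv$. For a field $u$, write $u^\sharp(t,y,p)=u(t,y+tv)$. With $L^\sharp=E^\sharp+\kappa v\times B^\sharp$, the Vlasov equation and the scattering condition become
\begin{equation}
\tag{V$_g$}\label{Vg}
\partial_tg+\mcV_Ug=\nu v\cdot E^\sharp,\qquad g(t)\to h\ \text{ as }t\to\infty,\qquad\mcV_U:=L^\sharp\cdot(\nabla_p-tD\nabla_y).
\end{equation}
The current splits into the free current of $h$, the linear response of the background, and a nonlinear part. This turns the problem into an equation $U=\Phi(U)$ for the fields alone.

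The linearized system is unitary in the classical energy norm \cite{KO}, a structure that is used for linear scattering theory in \cite{Des,Weder}. We combine unitarity with the fact that a long-wave electric field is an approximate eigenvector for the square of the generator. Two integrations by parts in time, as in \cite{IPWW,NWZ}, then show that a slowly varying current of size $t^{-d}$ produces a field of size $t^{-d-1}$. In vacuum that field would have size $t^{-d+1}$. No analysis of the dispersion relation is needed.

At the rate $t^{-4}$, the nonlinearity is critical, and we prove two estimates for it. The first gains a power of $t$ but loses a derivative. It yields approximate solutions of arbitrary accuracy, in an induction like that of \cite{MPB1}. The second neither gains time decay nor loses derivatives, but its constant is $O(b^{-2})$ on differences that decay like $t^{-b}$. For $\kappa=1$ it uses $|v|<1$, in the spirit of Glassey and Strauss \cite{GStr}. Taking $b$ large replaces the smallness of $h$. The general plan of correcting an accurate approximate solution from $t=\infty$ is standard; see \cite{ST} for the vacuum case. A late starting time is used for large final states in \cite{BCR}.

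\section{Preliminary Lemmas}
\label{sec:lemmas}

\subsection{Further Notation and Preliminary Estimates}
The matrix $D=\gamma^{-1}(I-\kappa v\otimes v)$ is symmetric, with $\det D=\gamma^{-5}$ and $D^{-1}=\gamma(I+\kappa p\otimes p)$. All derivatives of $v$ of positive order are bounded, while $D^{-1}$ and its derivatives are $O(\jb p^3)$. For $1\leq t\leq s$, we have
\begin{equation}
\label{basic}
|u|_{M,t}\leq(s/t)^{3/2}|u|_{M,s},\qquad|\nabla u|_{M,t}\lesssim t^{-1}|u|_{M+1,t},\qquad\|\nabla^iu\|_\infty\lesssim t^{-i}|u|_{i+2,t}.
\end{equation}
Let $\Sigma^d$ be the space of functions $u(t,x)$ on $t\geq1$ that satisfy $|\partial_t^iu(t)|_M\lesssim t^{-d-i}$ for all $i,M\in\N_0$. Derivatives in $t$ or $x$ map $\Sigma^d$ into $\Sigma^{d+1}$, and $\Pi$ preserves $\Sigma^d$.

The function $g$ consists of a part that is localized in $y$ and a smaller polarization cloud that spreads over $|y|\sim t$. One weight controls both. For $\lambda\geq1$, define
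$$W_\lambda(y)=\big(\jb y^{-4}+\lambda^{-3}\big)^{-1/2},\qquad\|a\|_{M,n,\lambda}=\sum_{|\alpha|\leq M}\big\|\jb p^nW_\lambda\,\partial_{y,p}^\alpha a\big\|_{L^2(\R^6)}.$$
The weight increases with $\lambda$ and satisfies
$$2^{-1/2}\leq W_\lambda\leq\min\{\jb y^2,\lambda^{3/2}\},\qquad|\nabla W_\lambda|\leq2W_\lambda.$$
Finally, define the momentum average
$$\mcM_ta(x)=\int a(x-tv,p)\,dp.$$

\begin{lemma}
\label{Lavg}
For $t\geq1$ and $M\in\N_0$, we have $|\mcM_ta|_{M,t}\lesssim t^{-3}\|a\|_{M,3M+3,t}$.
\end{lemma}

\begin{proof}
Since $dp=\gamma^5dv$,
$$\int W_t^{-2}(x-tv)\jb p^{-6}\,dp\leq\int\jb{x-tv}^{-4}\,dv+t^{-3}\int\jb p^{-6}\,dp\lesssim t^{-3}.$$
The Cauchy-Schwarz inequality gives $\|\mcM_ta\|_{L^2}\lesssim t^{-3/2}\|a\|_{0,3,t}$, which is the case $M=0$. Next, the integral of a total $p$-derivative vanishes, so
\begin{equation}
\label{ibp}
\mcM_t\big((\nabla_p-tD\nabla_y)a\big)=0.
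\end{equation}
It follows that $t\partial_{x_i}\mcM_ta=\mcM_t\big(\sum_l\partial_{p_l}((D^{-1})_{il}a)\big)$. Applying this identity up to $M$ times completes the proof.
\end{proof}

\begin{lemma}
\label{Lprod}
Let $s,\lambda\geq1$ and $u^\sharp(y,p)=u(y+sv)$. For every multi-index $\beta$,
\begin{equation}
\label{prod0}
\|(\partial^\beta u^\sharp)a\|_{0,n,\lambda}\lesssim\min\big\{|u|_{|\beta|+2,s}\|a\|_{0,n,\lambda},\ |u|_{|\beta|,s}\|a\|_{2,n+3,\lambda}\big\}.
\end{equation}
If $M\geq3$ and $\psi(p)$ is a Schwartz function, then
\begin{equation}
\label{prod}
\|u^\sharp a\|_{M,n,\lambda}\lesssim|u|_{M,s}\|a\|_{M,n+3,\lambda},\qquad\|u^\sharp\psi\|_{M,n,\lambda}\lesssim\lambda^{3/2}s^{3/2}|u|_{M,s}.
\end{equation}
The constants do not depend on $s$ or $\lambda$.
\end{lemma}

\begin{proof}
Put $w=u(s\,\cdot)$, so that $u^\sharp=w(v+y/s)$. Then $|\partial^\beta u^\sharp|\lesssim\sum_{|\beta'|\leq|\beta|}|(\partial^{\beta'}w)(v+y/s)|$, and hence
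$$\|\partial^\beta u^\sharp\|_\infty\lesssim|u|_{|\beta|+2,s},\quad\sup_y\|\jb p^{-3}\partial^\beta u^\sharp\|_{L^2_p}\lesssim|u|_{|\beta|,s},\quad\sup_p\|\partial^\beta u^\sharp\|_{L^2_y}\lesssim s^{3/2}|u|_{|\beta|,s}.$$
The first two bounds and the embedding $H^2_p\subset L^\infty_p$ give \eqref{prod0}. For the first estimate in \eqref{prod}, apply Leibniz's rule. Use the first alternative in \eqref{prod0} when $|\beta|\leq M-2$, and the second otherwise. The other estimate follows from the $L^2_y$ bound and $W_\lambda\leq\lambda^{3/2}$.
\end{proof}

\subsection{Expansion of the Free Current}
Let $j_h(t)=\mcM_t(vh)$. The next lemma is the expansion of \cite{MPB1,MPB2}, with a remainder estimate that includes time derivatives.

\begin{lemma}
\label{Lfree}
For every $m\in\N_0$, we have $t^{-3-m}j_m(x/t)\in\Sigma^{3+m}$ and
$$j_h(t,x)-\sum_{\ell=0}^mt^{-3-\ell}j_\ell(x/t)\in\Sigma^{4+m}.$$
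Moreover, $\Pi j_\ell\equiv0$ implies $\rho_\ell\equiv0$, and the converse holds if $\kappa=0$.
\end{lemma}

\begin{proof}
Changing variables gives $j_h=t^{-3}\Psi(1/t,x/t)$, where
$$\Psi(\sigma,q)=\int(q-\sigma y)\,\tilde h(y,q-\sigma y)\,dy.$$
This is a smooth function of $\sigma\in[0,1]$ with values in the Schwartz space. For any such function, $t^{-d}\Psi(1/t,x/t)$ belongs to $\Sigma^d$, because its time derivative has the same form with $d+1$ in place of $d$. Taylor's formula in $\sigma$ now yields the expansion, with coefficients \eqref{multipoles}.

The density $\mcM_th$ has the analogous expansion with coefficients $\rho_\ell$. Comparing powers of $t$ in $\partial_t\mcM_th+\dv j_h=0$ gives
$$\dv j_\ell=(3+\ell)\rho_\ell+q\cdot\nabla\rho_\ell.$$
A smooth function on $\R^3$ that is homogeneous of negative degree vanishes. Hence $\dv j_\ell\equiv0$ if and only if $\rho_\ell\equiv0$, which proves the last assertion.
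\end{proof}

\subsection{Bounds on the Response of the Background}
Let $J(t,x)$ be a current with $|J(t)|_0\lesssim t^{-3}$, so that $\|J(t)\|_{L^2}$ is integrable in time. We consider the linear system
\begin{equation}
\label{lin}
\left\{
\begin{aligned}
&\partial_t\phi+v\cdot\nabla_x\phi=v\cdot E,\\
&\partial_tE=\kappa\curl B-\Pi\int\nu v\phi\,dp-\Pi J,\\
&\partial_tB=-\kappa\curl E,
\end{aligned}
\right.
\end{equation}
for $Z=(\phi,E,B)$ in the space $\mcH=L^2(\nu\,dx\,dp)\times\Pi L^2\times L^2$.

At frequency $k\neq0$, the generator acts on $L^2(\nu\,dp)\times\Pi_k\mathbb C^3\times\mathbb C^3$, where $\Pi_k$ is the symbol of $\Pi$, by
$$\mcL(\phi,\xi,\eta)=\Big(-ik\cdot v\,\phi+v\cdot\xi,\ \ \kappa\,ik\times\eta-\Pi_k\int\nu v\phi\,dp,\ \ -\kappa\,ik\times\xi\Big).$$
This is the sum of a skew-adjoint multiplication operator and a bounded skew-adjoint operator. Thus $e^{t\mcL}$ is unitary. Put $\iota\xi=(0,\Pi_k\xi,0)$. The unique solution of \eqref{lin} that tends to zero in $\mcH$ as $t\to\infty$ is
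\begin{equation}
\label{duh}
\hat Z(t,k)=\int_t^\infty e^{(t-s)\mcL}\iota\hat J(s,k)\,ds.
\end{equation}
We write $\mcR J=(E,B)$ for its field components. Note that $\mcR J=\mcR\Pi J$, that $B=0$ if $\kappa=0$, and that
\begin{equation}
\label{L1}
|\widehat{\mcR J}(t,k)|\leq\int_t^\infty|\hat J(s,k)|\,ds.
\end{equation}
For slowly varying currents, the background improves this bound by two powers of $t$.

\begin{lemma}
\label{Lscreen}
For $d\geq3$, the operator $\mcR$ maps $\Sigma^d$ continuously into $\Sigma^{d+1}$.
\end{lemma}

\begin{proof}
We claim that
\begin{equation}
\label{L2}
|\hat E(t,k)|\lesssim\int_t^\infty\big(|k|^2|\hat J(s,k)|+|\partial_s^2\hat J(s,k)|\big)\,ds.
\end{equation}
For $|k|\geq1$, this follows from \eqref{L1}, so assume $|k|\leq1$. For $\xi\in\Pi_k\mathbb C^3$, we compute
\begin{equation}
\label{powers}
\mcL\iota\xi=(v\cdot\xi,\ 0,\ -\kappa\,ik\times\xi),\qquad
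\mcL^2\iota\xi=\big(-i(k\cdot v)(v\cdot\xi),\ \kappa\,k\times(k\times\xi)-\omega^2\xi,\ 0\big).
\end{equation}
Therefore $K:=(\mcL^2+\omega^2)\iota$ has norm $O(|k|)$.

Let $\mcG(\tau)=\iota^*e^{\tau\mcL}\iota$, so that $\hat E(t)=\int_t^\infty\mcG(t-s)\hat J(s)\,ds$. Since $\mcL^2$ is self-adjoint, we have $(\partial_\tau^2+\omega^2)^2\mcG=K^*e^{\tau\mcL}K$. Equivalently,
$$\omega^4\mcG(\tau)=K^*e^{\tau\mcL}K-\Gamma''(\tau),\qquad\Gamma:=\mcG''+2\omega^2\mcG.$$
The first term is $O(|k|^2)$, uniformly in $\tau$. By \eqref{powers}, $\Gamma$ and $\Gamma'$ are uniformly bounded.

Furthermore, $\Gamma'(0)=0$. Indeed, $\iota^*\mcL\iota=0$ by \eqref{powers}. The entries of $\iota^*\mcL^3\iota=-(\mcL\iota)^*\mcL^2\iota$ are integrals of $\nu$ against cubic forms in $v$, and these vanish by parity. Two integrations by parts thus give
$$\int_t^\infty\Gamma''(t-s)\hat J(s)\,ds=\int_t^\infty\big(\Gamma(t-s)-\Gamma(0)\big)\partial_s^2\hat J(s)\,ds,$$
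which proves \eqref{L2}.

By \eqref{L2}, \eqref{basic}, and Minkowski's inequality,
$$|E(t)|_M\lesssim\int_t^\infty(s/t)^{3/2}s^{-d-2}\,ds\lesssim t^{-d-1}.$$
The same bound holds for $B(t)=\kappa\int_t^\infty\curl E(s)\,ds$. Finally, $\mcR$ commutes with $\partial_t$, so time derivatives are estimated in the same way.
\end{proof}

Next, we determine the response to a single multipole.

\begin{lemma}
\label{Lprofile}
Let $U^*=\mcR\big(t^{-3-m}j_m(x/t)\big)$. There is $\mcU_m=(\mcE_m,\mathcal B_m)$ such that, for every $M$,
$$\big\|t^{4+m}U^*(t,t\,\cdot)-\mcU_m\big\|_{H^M}\lesssim t^{-2}.$$
It satisfies $\Pi\mcE_m=\mcE_m$ and \eqref{balance}. Moreover, $\mcE_m\equiv0$ if and only if $\Pi j_m\equiv0$.
\end{lemma}

\begin{proof}
Let $Z^*=(\phi^*,U^*)$ be given by \eqref{duh}. By Lemma \ref{Lscreen}, $U^*\in\Sigma^{4+m}$. For $r\in[1,2]$, define $Z_r=(\phi_r,E_r,B_r)$ by
$$\phi_r(t,x,p)=r^{3+m}\phi^*(rt,rx,p),\qquad(E_r,B_r)(t,x)=r^{4+m}U^*(rt,rx).$$
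The first and third equations of \eqref{lin} are invariant under this scaling. With $X_r=\partial_tE_r-\kappa\curl B_r$, the second equation becomes
$$r^{-2}X_r=-\Pi\int\nu v\phi_r\,dp-t^{-3-m}(\Pi j_m)(x/t).$$
Hence $Z_r-Z^*$ solves \eqref{lin} with current $-(1-r^{-2})X_r$. This current is bounded in $\Sigma^{5+m}$, uniformly in $r$. By Lemma \ref{Lscreen}, $(E_r,B_r)-U^*$ is uniformly bounded in $\Sigma^{6+m}$.

In terms of $u(t)=t^{4+m}U^*(t,t\,\cdot)$, this says that $\|u(rt)-u(t)\|_{H^M}\lesssim t^{-2}$ for $r\in[1,2]$. Summing over dyadic intervals, we obtain a limit $\mcU_m$ and the stated rate. The identity $\Pi E^*=E^*$ passes to the limit.

Now insert $\phi^*(t,x,p)=-\int_t^\infty v\cdot E^*(s,x+(s-t)v)\,ds$ into the second equation of \eqref{lin}. Set $x=tq$ and $s=\sigma t$, multiply by $t^{3+m}$, and let $t\to\infty$ in $L^2_q$. The contribution of $\partial_tE^*-\kappa\curl B^*\in\Sigma^{5+m}$ tends to zero. The remaining integral converges by dominated convergence, since a dilation by $\sigma$ costs only $\sigma^{3/2}$ in $L^2$. This gives \eqref{balance}, so $\mcE_m\equiv0$ implies $\Pi j_m\equiv0$. Conversely, $\Pi j_m\equiv0$ implies $U^*\equiv0$.
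\end{proof}

\subsection{Bounds on the Field of the Nonlinear Current}
Given an $\R^3$-valued function $N(s,y,p)$, define
\begin{equation}
\label{JN}
J_N(t)=-\int_t^\infty\Big[\mcM_tN(s)+(s-t)\sum_l\partial_{x_l}\mcM_t\big(vN_l(s)\big)\Big]\,ds.
\end{equation}
We will see that the nonlinear part of the current has this form.

\begin{lemma}
\label{Lnl}
For each $M\geq1$, there are $n$ and $C$, depending only on $M$ and $\mu$, with the following property. If $T\geq1$, $b\geq4$, and $\|N(s)\|_{M,n,s}\leq\delta s^{-b}$ for $s\geq T$, then for $t\geq T$,
$$|\mcR J_N(t)|_{M-1}\leq C\delta\,t^{-b-1}\qquad\text{and}\qquad|\mcR J_N(t)|_M\leq Cb^{-2}\delta\,t^{-b}.$$
\end{lemma}

\begin{proof}
All constants below are independent of $b$ and $T$. For $t\leq s$, we have $\|N(s)\|_{M,n,t}\leq\delta s^{-b}$. Lemma \ref{Lavg} and \eqref{basic} then give
$$|J_N(t)|_{M-1}\lesssim\delta t^{-3}\int_t^\infty(s/t)\,s^{-b}\,ds\lesssim\delta t^{-b-2}.$$
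The first estimate follows from \eqref{L1} and \eqref{basic}.

For the second, let $U_0=(E_0,B_0)$ be the vacuum field of $J_N$. That is, $U_0$ tends to zero in $L^2$ and solves
$$\partial_tE_0=\kappa\curl B_0-\Pi J_N,\qquad\partial_tB_0=-\kappa\curl E_0.$$
Let $Z$ be given by \eqref{duh} with $J=J_N$. Then $Z-(0,U_0)$ solves $\partial_t\hat Y=\mcL\hat Y+(v\cdot\hat E_0,0,0)$ and tends to zero. By unitarity,
\begin{equation}
\label{vac}
|\widehat{\mcR J_N}(t,k)|\leq|\hat U_0(t,k)|+\omega\int_t^\infty|\hat E_0(s,k)|\,ds.
\end{equation}

To estimate $U_0$, put $\theta=k/|k|$ and let $\hat N$ denote the Fourier transform of $N$ in $y$. Then
$$\hat J_N(\tau,k)=-\int_\tau^\infty\!\!\int e^{-i\tau k\cdot v}\big[\hat N(s)+i|k|(s-\tau)\,v\,(\theta\cdot\hat N(s))\big]\,dp\,ds.$$
Let $r(s,\tau,k)=\int e^{-i\tau k\cdot v}\hat N(s)\,dp$, which is the Fourier transform of $\mcM_\tau N(s)$. We have $\theta\cdot\hat J_N(\tau)=\int_\tau^\infty\partial_\tau[(s-\tau)\,\theta\cdot r(s,\tau)]\,ds$. Hence the longitudinal field is
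\begin{equation}
\label{long}
\theta\cdot\hat E_0(t)=\int_t^\infty\theta\cdot\hat J_N(\tau)\,d\tau=-\int_t^\infty(s-t)\,\theta\cdot r(s,t)\,ds.
\end{equation}
If $\kappa=0$, there is no other component.

If $\kappa=1$, let $\perp$ denote projection orthogonal to $\theta$. Since $\theta\cdot\hat B_0=0$, the remaining components are controlled by $Y_\pm=\hat E_0^\perp\pm\theta\times\hat B_0$. These satisfy $\partial_tY_\pm=\pm i|k|Y_\pm-\hat J_N^\perp$, so
$$|Y_\pm(t)|\leq\Big|\int_t^\infty e^{\mp i|k|\tau}\hat J_N(\tau)\,d\tau\Big|.$$
The number $c=\theta\cdot v\pm1$ satisfies $|c|\geq1-|v|\geq(2\gamma^2)^{-1}$. An integration by parts gives
$$\int_t^si|k|(s-\tau)e^{-i\tau|k|c}\,d\tau=\frac1c\Big[(s-t)e^{-it|k|c}-\int_t^se^{-i\tau|k|c}\,d\tau\Big],$$
which removes the factor $|k|$. Therefore
\begin{equation}
\label{trans}
|Y_\pm(t)|\leq\int_t^\infty\Big[(s-t)|r_\pm(s,t)|+\int_t^s\big(|r(s,\tau)|+|r_\pm(s,\tau)|\big)\,d\tau\Big]\,ds.
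\end{equation}
Here $r_\pm(s,\tau,k)$ is the value at $\vartheta=k/|k|$ of the Fourier transform of
$$\mcM_\tau\Big(\frac{v\,(\vartheta\cdot N(s))}{\vartheta\cdot v\pm1}\Big),\qquad\vartheta\in\mathbb S^2.$$

For each $k$, we bound this value by the $H^2(\mathbb S^2)$ norm in $\vartheta$. We then exchange the integrals in $k$ and $\vartheta$ and apply Lemma \ref{Lavg} for each fixed $\vartheta$. This is possible because all derivatives of $(\vartheta\cdot v\pm1)^{-1}$ in $(\vartheta,p)$ grow at most polynomially in $p$. Applying Lemma \ref{Lavg} also to $r$, and taking $n$ sufficiently large, we find for $t\leq\tau\leq s$ that
$$\big\|\jb{tk}^Mr(s,\tau)\big\|_{L^2}+\big\|\jb{tk}^Mr_\pm(s,\tau)\big\|_{L^2}\lesssim\tau^{-3/2}\|N(s)\|_{M,n,\tau}\leq\delta\,t^{-3/2}s^{-b}.$$
For $\kappa=0$ only the bound on $r$ is needed. In both cases, \eqref{long} and \eqref{trans} yield
$$|U_0(t)|_M\lesssim\delta t^{-3}\int_t^\infty(s-t)s^{-b}\,ds=\frac{\delta\,t^{-b-1}}{(b-1)(b-2)}.$$
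We insert this into \eqref{vac} and use $\int_t^\infty(s/t)^{3/2}s^{-b-1}\,ds\leq t^{-b}$ to obtain the second estimate.
\end{proof}

\section{Proofs of Theorems}
\label{sec:proofs}

For a continuous field $U$ on $[T,\infty)\times\R^3$ with $T\geq1$, define
$$[U]_{M,b}=\sup_{t\geq T}t^b|U(t)|_M.$$
We first record how the solution of \eqref{Vg} depends on $U$.

\begin{lemma}
\label{Lg}
Let $M\geq6$, $n\geq0$, and $A>0$. If $[U]_{M,4}\leq A$, then \eqref{Vg} has a unique $C^1$ solution $g=g[U]$ that converges uniformly to $h$, and
$$\|g(t)\|_{M,n,t}\leq C.$$
Set $N[U]=DL^\sharp g[U]$. If $[U_1]_{M,4}\leq A$, $[U_2]_{M+1,4}\leq A$, and $b\geq4$, then
$$\big\|N[U_1](t)-N[U_2](t)\big\|_{M,n,t}\leq C\,t^{-b}\,[U_1-U_2]_{M,b}.$$
The constant $C$ depends only on $M,n,A,\mu,h$. The same constant works for $\varepsilon h$ with $|\varepsilon|\leq1$.
\end{lemma}

\begin{proof}
See Section \ref{sec:g}.
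\end{proof}

Note that $N[0]=0$. We may therefore define, whenever $[U]_{6,4}<\infty$,
$$\Phi(U)=\mcR j_h+\mcR J_{N[U]}.$$
The values of $\Phi(U)$ at time $t$ depend only on the values of $U$ on $[t,\infty)$. By \eqref{duh}, $\Phi(U)$ is continuous in time with values in $L^2$. Together with the bounds below, this makes it a continuous field.

Lemmas \ref{Lnl} and \ref{Lg} give the two estimates announced in the introduction. If $M\geq6$, $b\geq4$, $[U_1]_{M,4}\leq A$, and $[U_2]_{M+1,4}\leq A$, then
\begin{align}
[\Phi(U_1)-\Phi(U_2)]_{M-1,b+1}&\leq C_{M,A}\,[U_1-U_2]_{M,b},\label{gain}\\
[\Phi(U_1)-\Phi(U_2)]_{M,b}&\leq C_{M,A}\,b^{-2}\,[U_1-U_2]_{M,b}.\label{crit}
\end{align}
It is essential that $C_{M,A}$ does not depend on $b$ or $T$.

\begin{proof}[Proof of Theorem \ref{T1}]
Fix any $m$ for which \eqref{Cm} holds. The value $m=0$ is always allowed; general $m$ is needed for Theorem \ref{T3}.

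\step{1}{Reduction to a fixed point}
Let $[U]_{6,4}<\infty$ and $g=g[U]$. By Lemma \ref{Lg}, the only classical solution of the Vlasov equation with field $U$ and scattering state $h$ is $F=\mu+g(t,x-tv,p)$. We show that $(F,U)$ solves the field equations if and only if $U=\Phi(U)$.

Integrating \eqref{Vg} gives
$$g(t)=h-\int_t^\infty\nu v\cdot E^\sharp(s)\,ds+\int_t^\infty(\mcV_Ug)(s)\,ds.$$
The operator $\nabla_p-sD\nabla_y$ annihilates functions of $y+sv$. Also $\nabla_p\cdot(v\times B)=0$, because $D$ is symmetric. Hence, with $Q=L^\sharp g$ and $N=DQ=N[U]$,
$$(\mcV_Ug)(s)=(\nabla_p-sD\nabla_y)\cdot Q(s)=(\nabla_p-tD\nabla_y)\cdot Q(s)-(s-t)\dv_yN(s).$$
We multiply by $v$, apply $\mcM_t$, and use \eqref{ibp}. This yields
\begin{equation}
\label{jsplit}
j=j_h+\int\nu v\phi\,dp+J_{N[U]},\qquad\phi(t,x,p):=-\int_t^\infty v\cdot E(s,x+(s-t)v)\,ds.
\end{equation}
Since $\|U(t)\|_{L^2}\lesssim t^{-5/2}$, the function $\phi$ is the unique solution of the first equation in \eqref{lin} that tends to zero in $L^2(\nu\,dx\,dp)$.

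Suppose that \eqref{P} or \eqref{M} holds. Then
\begin{equation}
\label{ampere}
\Pi E=E,\qquad\partial_tE=\kappa\curl B-\Pi j,\qquad\partial_tB=-\kappa\curl E.
\end{equation}
For $\kappa=0$, this uses the continuity equation $\partial_t\rho+\dv j=0$. By \eqref{jsplit}, the triple $(\phi,E,B)$ solves \eqref{lin} with $J=j_h+J_{N[U]}$, and it tends to zero in $\mcH$. Thus $U=\Phi(U)$.

Conversely, if $U=\Phi(U)$, then \eqref{lin} and \eqref{jsplit} give \eqref{ampere}, with $B=0$ if $\kappa=0$. By the continuity equation, $\dv E-\rho$ and $\dv B$ are independent of time. Both tend to zero in $L^2$, because $\|\rho(t)\|_{L^2}\lesssim t^{-3/2}$ by Lemmas \ref{Lavg} and \ref{Lg}. Hence both vanish, and \eqref{P} or \eqref{M} holds. The equations \eqref{ampere} also show that $U$ is $C^1$, so the solution is classical.

\step{2}{Approximate solutions}
On $[1,\infty)$, define $U^{(-1)}=0$ and $U^{(i+1)}=\Phi(U^{(i)})$. By \eqref{Cm} and Lemmas \ref{Lfree} and \ref{Lscreen},
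$$U^{(0)}=\mcR j_h\in\Sigma^{4+m}.$$
We claim that
\begin{equation}
\label{iter}
[U^{(i)}-U^{(i-1)}]_{M,\,4+m+i}<\infty\qquad\text{for all }i,M\in\N_0.
\end{equation}
This holds for $i=0$. If it holds up to $i$, then $U^{(i)}$ and $U^{(i-1)}$ have finite $[\,\cdot\,]_{M,4}$ norms for every $M$. Then \eqref{gain} gives the claim for $i+1$.

\step{3}{Existence}
Fix $M\geq7$ and let $A=2+\sup_{t\geq1}t^4|U^{(0)}(t)|_{M+1}$. Choose an integer $b\geq5+m$ such that
$$b^{-2}\max\{C_{M-1,A},\,C_{M,A}\}\leq\tfrac12.$$
Let $V=U^{(b)}$. By \eqref{iter}, $|V-U^{(0)}|_{M+1}\lesssim t^{-5-m}$ and $|\Phi(V)-V|_M\lesssim t^{-b-1}$. We can therefore choose $T\geq1$ such that, on $[T,\infty)$,
\begin{equation}
\label{chooseT}
[V-U^{(0)}]_{M+1,4}\leq1,\qquad[\Phi(V)-V]_{M,b}\leq\tfrac12.
\end{equation}

Let $\mathfrak B$ be the set of continuous fields on $[T,\infty)\times\R^3$ with $[U-V]_{M,b}\leq1$. By weak lower semicontinuity of the $H^M$ norm, $\mathfrak B$ is complete in the metric $[U-U']_{M-1,b}$. We have $[V]_{M+1,4}\leq A$, and $[U]_{M,4}\leq A$ for all $U\in\mathfrak B$. Applying \eqref{crit} at order $M$ with $U_2=V$, we find
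$$[\Phi(U)-V]_{M,b}\leq\tfrac12[U-V]_{M,b}+\tfrac12\leq1.$$
Thus $\Phi$ maps $\mathfrak B$ into itself. By \eqref{crit} at order $M-1$, it is a contraction. Its fixed point gives a solution satisfying \eqref{class}, and moreover
\begin{equation}
\label{close}
[U-U^{(0)}]_{M,\,5+m}<\infty.
\end{equation}
Since $F$ is constant along characteristics, $\mu+h\geq0$ implies $F\geq0$.

If $h$ is replaced by $\varepsilon h$ with $|\varepsilon|\leq1$, we may keep the same $A$ and $b$. The field $U^{(0)}$ is linear in $\varepsilon$, so the induction in Step 2 shows that each quantity in \eqref{iter} is $O(|\varepsilon|)$. Hence \eqref{chooseT} holds with $T=1$ when $|\varepsilon|$ is small.

\step{4}{Uniqueness}
Let $A_0=1+\sup_{t\geq1}t^4|U^{(0)}(t)|_7$. Choose an integer $b_0\geq5$ with $b_0^{-2}C_{6,A_0}\leq\frac12$, and put $M_0=b_0+3$. This choice also works for $\varepsilon h$ with $|\varepsilon|\leq1$.

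Suppose that $U$ and $U'$ are the fields of two solutions that satisfy \eqref{class} on $[T,\infty)$, with $M\geq M_0$. By Step 1, both are fixed points of $\Phi$. Since $M\geq8$, estimate \eqref{gain} with $U_2=0$ gives
$$|U-U^{(0)}|_7+|U'-U^{(0)}|_7\lesssim t^{-5}.$$
Hence there is $T_1\geq T$ such that $t^4|U|_7\leq A_0$ and $t^4|U'|_7\leq A_0$ for $t\geq T_1$.

Next, start from $[U-U']_{M-1,4}<\infty$ and apply \eqref{gain} a total of $b_0-4$ times. Since $M-1-(b_0-4)\geq6$, we obtain $[U-U']_{6,b_0}<\infty$. On $[T_1,\infty)$, estimate \eqref{crit} bounds this quantity by half of itself. Therefore $U=U'$ for $t\geq T_1$.

It follows that $[U-U']_{6,b}$, taken over all of $[T,\infty)$, is finite for every $b$. We apply \eqref{crit} once more, now with $A=\max\{[U]_{7,4},[U']_{7,4}\}$ and $b$ sufficiently large. This gives $U=U'$ on $[T,\infty)$, and the distribution functions then agree by Lemma \ref{Lg}.
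\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $M\geq M_0$ be arbitrary. By uniqueness, the solution coincides for large $t$ with the one constructed in Step 3 for this $M$ and the given $m$. Thus \eqref{close} holds on some half-line. By \eqref{Cm} and Lemma \ref{Lfree},
$$\Pi j_h-t^{-3-m}(\Pi j_m)(x/t)\in\Sigma^{4+m}.$$
Lemma \ref{Lscreen} then shows that $U^{(0)}-U^*\in\Sigma^{5+m}$, where $U^*$ is as in Lemma \ref{Lprofile}. Combining these facts with that lemma, we obtain for large $t$
$$\big\|t^{4+m}U(t,t\,\cdot)-\mcU_m\big\|_{H^M}\lesssim t^{-1}.$$
Since $M$ is arbitrary, Sobolev embedding gives \eqref{profile}. The stated properties of $\mcU_m$ are part of Lemma \ref{Lprofile}.

Finally, Lemma \ref{Lg} and Sobolev embedding in $\R^6$ give $\|\nabla_{y,p}g(t)\|_\infty\lesssim1$. Hence \eqref{Vg} yields $\|\partial_tg(t)\|_\infty\lesssim t\|U(t)\|_\infty\lesssim t^{-3-m}$. Integrating over $[t,\infty)$ proves \eqref{scatrate}.
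\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
As in \cite{MPB1}, we choose a scattering state whose low spatial moments vanish. Take $\chi\in C_c^\infty(\R^3)$ with $\int\chi=1$, and a nonzero $\psi\in C_c^\infty(\R^3)$ supported in $\{\mu>0\}$. Set
$$h(y,p)=\varepsilon\,\partial_{y_1}^m\chi(y)\,\psi(p).$$
For small $\varepsilon>0$, we have $\mu+h\geq0$. Theorem \ref{T1} then provides a nonnegative solution on $[1,\infty)$.

For $|\beta|\leq m$, the integral $\int(-y)^\beta\partial_{y_1}^m\chi\,dy$ equals $m!$ if $\beta=(m,0,0)$ and vanishes otherwise. Hence \eqref{Cm} holds, and $\rho_m=\varepsilon\,\partial_{q_1}^m(\gamma^5\psi)$, where $\gamma^5\psi$ is regarded as a function of $q=v(p)$. This function is nonzero and compactly supported, so $\rho_m\not\equiv0$. By Lemma \ref{Lfree}, $\Pi j_m\not\equiv0$, and Theorem \ref{T3} gives $\mcE_m\not\equiv0$.

A nonzero $L^2$ function is not a polynomial, so $\nabla^i\mcE_m\not\equiv0$ for every $i$. The asserted rates now follow from \eqref{profile}. If $\kappa=0$, then $\mcE_m$ is a nonzero gradient in $L^2$, so $\dv\mcE_m\not\equiv0$. Since $\rho=\dv E$, we conclude that $\|\rho(t)\|_\infty\sim t^{-5-m}$.
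\end{proof}

\section{Derivatives of the Translated Distribution}
\label{sec:g}

\begin{proof}[Proof of Lemma \ref{Lg}]
Implicit constants in this proof depend only on $M,n,A,\mu,h$.

\step{1}{A transport estimate}
Let $[U]_{M,4}\leq A$. Each coefficient of $\mcV_U$ is a sum of terms $t^i\zeta(p)u^\sharp$. Here $i\in\{0,1\}$, $u$ is a component of $U$, and $\zeta$ is bounded together with all its derivatives. The coefficients are therefore $O(t^{-3})$ in $C^1(\R^6)$, so the flow of $\mcV_U$ is $C^1$ and has a limit as $t\to\infty$. The vector field is divergence-free, because $(\nabla_p-tD\nabla_y)\cdot L^\sharp=0$.

Consider the problem
$$\partial_ta+\mcV_Ua=G,\qquad a(t)\to a_\infty\ \text{ uniformly as }t\to\infty,$$
where $a_\infty$ is a Schwartz function and $G$ is continuous with $\int_T^\infty\|G\|_\infty\,ds<\infty$. Any $C^1$ solution is given by integration along the flow, and so is unique. For $G=\nu v\cdot E^\sharp$, which is $O(t^{-4})$ in $C^1(\R^6)$, the same formula produces the $C^1$ solution $g[U]$. We claim that, uniformly in $\lambda\geq1$,
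\begin{equation}
\label{transport}
\|a(t)\|_{M,n,\lambda}\lesssim\|a_\infty\|_{M,n+3,\lambda}+\int_t^\infty\|G(s)\|_{M,n+3,\lambda}\,ds.
\end{equation}
It suffices to prove this for smooth coefficients and sources, with data prescribed at a finite time. The general case then follows by mollification and weak lower semicontinuity, since the constants are uniform.

The weight $w=\jb p^nW_\lambda$ satisfies $|\nabla w|\lesssim w$, so $|\mcV_Uw|\lesssim s^{-3}w$ at time $s$. The $L^2$ estimate for $w\,\partial^\alpha a$ thus reads
$$-\frac{d}{ds}\|\partial^\alpha a\|_{0,n,\lambda}\lesssim s^{-3}\|\partial^\alpha a\|_{0,n,\lambda}+\big\|[\partial^\alpha,\mcV_U]a\big\|_{0,n,\lambda}+\|\partial^\alpha G\|_{0,n,\lambda}.$$
The commutator is a sum of terms in which $\partial^\beta$, with $1\leq|\beta|\leq|\alpha|$, falls on a coefficient and multiplies $\nabla\partial^{\alpha-\beta}a$.

If $|\beta|\leq M-2$, the first alternative in \eqref{prod0} bounds such a term by $s^{-3}\|a\|_{|\alpha|,n,\lambda}$. This covers all terms with $|\alpha|\leq4$, since $M\geq6$. Gronwall's inequality therefore gives, for every $n$,
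\begin{equation}
\label{low}
\|a(t)\|_{4,n,\lambda}\lesssim\|a_\infty\|_{4,n,\lambda}+\int_t^\infty\|G(s)\|_{4,n,\lambda}\,ds.
\end{equation}
If $|\alpha|\leq M$ and $|\beta|\geq M-1$, then $\nabla\partial^{\alpha-\beta}a$ involves at most two derivatives. The second alternative in \eqref{prod0} bounds the term by $s^{-3}\|a\|_{4,n+3,\lambda}$, which is controlled by \eqref{low}. A second application of Gronwall's inequality proves \eqref{transport}.

\step{2}{The bound on $g$}
Fix $t$, and apply \eqref{transport} with $\lambda=t$, $a_\infty=h$, and $G=\nu v\cdot E^\sharp$. Using $W_t\leq\jb y^2$ for the datum and the second estimate in \eqref{prod} for the source, we find
$$\|g(t)\|_{M,n,t}\lesssim1+t^{3/2}\int_t^\infty s^{3/2}s^{-4}\,ds\lesssim1.$$
The datum enters only through its norm, so the same bound holds for $\varepsilon h$ with $|\varepsilon|\leq1$.

\step{3}{Differences}
Let $g_i=g[U_i]$ and $\delta=[U_1-U_2]_{M,b}$. The difference tends uniformly to zero and solves
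$$(\partial_t+\mcV_{U_1})(g_1-g_2)=\nu v\cdot(E_1-E_2)^\sharp-\mcV_{U_1-U_2}\,g_2.$$
By Step 2 at order $M+1$, for every $n'$ and $s\geq t$ we have
$$\|g_2(s)\|_{M+1,n',t}\leq\|g_2(s)\|_{M+1,n',s}\lesssim1.$$
Hence \eqref{transport} and \eqref{prod} give, for every $n$ and uniformly in $b\geq4$,
$$\|(g_1-g_2)(t)\|_{M,n,t}\lesssim\delta\int_t^\infty\big(t^{3/2}s^{3/2-b}+s^{1-b}\big)\,ds\lesssim\delta\,t^{4-b}.$$
Finally,
$$N[U_1]-N[U_2]=D(L_1^\sharp-L_2^\sharp)\,g_2+DL_1^\sharp\,(g_1-g_2).$$
By \eqref{prod}, the $\|\cdot\|_{M,n,t}$ norm of the right side is at most a constant times $\delta t^{-b}+t^{-4}\,\delta t^{4-b}$. This completes the proof.
\end{proof}

\end{document}
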